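\documentclass{amsart}

\usepackage{amsfonts, amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\ACF}{\operatorname{ACF}_0}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\U}{\mathbb U}
\newcommand{\alt}{\sideset{}{^\pm}\sum}

\title[Analysable covers of finite type]{The analysable covers of finite type of an algebraically closed field}
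\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An uncountably categorical cover of $\ACF$ is of \emph{finite type} if each of its finite-dimensional models is finitely generated over its field.
These covers are classified: over the prime model they are the finite towers of explicit covers whose automorphisms are tensor fields.
It follows that they are interpretable in $\ACF$, that over the prime model they have finite languages and are countable in number, and that only the internal ones have the canonical base property.
Along the way it is shown, for every algebraically closed field $k$ of characteristic zero, that the simple admissible semilinear representations of $\Aut(F/k)$ are the Schur functors of $\Omega_{F/k}$.
Rovinsky had proved this for $k=\Qb$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

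\noindent
An uncountably categorical structure is built from a strongly minimal set in finitely many steps, each of which attaches a definable family of internal sets to what has been built already.
This is Zilber's ladder theorem~\cite{zilber}.
A single internal set is governed by its liaison group, and Hrushovski~\cite{groupoids} showed that it is encoded in the base by a definable connected groupoid.
Haykazyan and Moosa~\cite{hm} did the same for a family with no relations between distinct fibres, and asked what replaces the groupoid when there are such relations.
Wang~\cite{wang}, following a suggestion of Hrushovski, gave an encoding by simplicial groupoids, which record a groupoid for every finite set of fibres; see also~\cite{kamensky}.
That encoding does not tell us which relations between fibres can occur.

More is known for totally categorical theories.
By work of Ahlbrandt and Ziegler~\cite{az} and Hrushovski~\cite{totcat} they have finite languages, and there are only countably many of them.
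What is special about that case is that finite-dimensional pieces of the structure are finite.
When the strongly minimal set is a pure algebraically closed field $F$ we have mainly examples.
Hrushovski and Zilber~\cite{hz} found finite covers that are not interpretable in any algebraically closed field.
Hrushovski, Palac\'in and Pillay~\cite{hpp} showed that the ring of dual numbers, whose automorphisms over $F$ are the derivations, fails the canonical base property, and Loesch~\cite{loesch} studied related covers of the additive group.

This paper classifies the covers of $\ACF$ that satisfy the analogous finiteness condition.
We say that a cover is of \emph{finite type} if every model whose field has finite transcendence degree is finitely generated over that field.
For a family of internal sets this means that finitely many of the fibres over such a field determine all the others.
So the fibres interact strongly, although the family need not be internal.
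Nothing is assumed about the form of the interaction, and we prove that it always comes from derivations.
To each partition $\lambda$ we attach an explicit cover $J_\lambda$ whose automorphisms over $F$ are the tensor fields of symmetry type $\lambda$.
The main result, Theorem~\ref{main}, is that \emph{once its prime model is named, an uncountably categorical cover of $\ACF$ is of finite type if and only if it is a finite tower of the $J_\lambda$.}
Such a cover is therefore interpretable in $\ACF$, the finiteness theorems of the totally categorical case hold for it, and it is either internal or contains the example of~\cite{hpp}.

There are two main ingredients.
The first, in Section~\ref{section-modules}, describes the admissible semilinear representations of $\Aut(F/k)$.
Rovinsky~\cite{rov-pgl,rov-adm} introduced these, described them for $k=\Qb$, and conjectured that for every algebraically closed $k$ of characteristic zero the simple ones are summands of tensor powers of $\Omega_{F/k}$.
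We prove this, independently of his results; to our knowledge it was open for $k\neq\Qb$.
The idea of passing to equivariant bundles on projective space is his, and our use of two commuting shifts is in the spirit of Sch\"afke and Singer~\cite{ss}.
The statement is an algebraic counterpart of the theorem of Epstein and Thurston~\cite{et} that natural bundles have finite order.
The second ingredient, in Section~\ref{section-ext}, is a vanishing theorem for extensions, which is a birational relative of the calculations of Breen~\cite{breen}.
Sections~\ref{section-liaison} and~\ref{section-classification} apply these to covers.
Covers that are not of finite type, and covers in positive characteristic, are not classified here.

\bigskip
\section{Preliminaries on covers}
\label{section-prelim}

\noindent
By a \emph{cover} we mean a complete theory $T$, in a countable language with finitely many sorts, one of which is an algebraically closed field $F$ of characteristic zero, such that every definable subset of $F^n$ is constructible, and is defined over $\Qb$ if it is $0$-definable.
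We work freely in $T^{\operatorname{eq}}$.
A definable set is \emph{internal} if it lies in the definable closure of $F$ and finitely many parameters.
The cover is \emph{analysable} if there are $0$-definable sets $S_0=F,S_1,\dots,S_q$, whose definable closure is everything, and $0$-definable maps $S_i\to A_i\subseteq\dcl(S_0\cup\dots\cup S_{i-1})$ with internal fibres.
For the following standard facts see~\cite{pillay} and the Appendix of~\cite{ch}.

\begin{fact}
\label{ladder}
A cover is analysable if and only if it is uncountably categorical.
In that case it is $\omega$-stable, and each model is prime and minimal over its field and is determined up to isomorphism by that field.
The countable model $\U$ whose field has infinite transcendence degree is saturated, and every algebraically closed subfield is the field of an elementary submodel.
\end{fact}

\begin{fact}
\label{galois}
Let $D$ be a set definable in $\U$ over a finite set $B$.
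\begin{itemize}
\item[(i)]
Permutations of $D$ that are elementary over $B$ extend to automorphisms of $\U$.
Tuples with the same type over $B\cup D$ are conjugate over $B\cup D$, and such a type is implied by its restriction to a finite set.
\item[(ii)]
If $D$ is internal then the liaison group $\Aut(D/F\cup B)$ and its action are definable.
It is definably isomorphic to an algebraic group, and some finite tuple from $D$ has trivial stabiliser.
\item[(iii)]
A reduct of $\U$ with the same automorphisms has the same $0$-definable sets.
\end{itemize}
\end{fact}

\begin{definition}
An analysable cover is of \emph{finite type} if, whenever $M$ is a model and $F(M)$ has finite transcendence degree, $M\subseteq\dcl(F(M),c)$ for some finite tuple $c$ from $M$.
\end{definition}

Internal covers are of finite type.
So is the ring $F[\varepsilon]/(\varepsilon^n)$ with its residue map: by Hensel's lemma a model is generated over its field by $\varepsilon$ and lifts of a transcendence basis.
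The prime model of a cover of finite type has field $\Qb$, so we can name it by naming $\Qb$ and finitely many further elements.
The result is again a cover of finite type.

Here are the building blocks.
Let $\Omega=\Omega_{F/\Q}$, let $\lambda$ be a partition of $j\geq1$, and let $e_\lambda\in\Q[\mathfrak S_j]$ be a Young idempotent.
Set $V_\lambda=\Omega^{\otimes j}/(1-e_\lambda)\Omega^{\otimes j}$, and for $a\in F^j$ let $v(a)$ be the image of $da_1\otimes\dots\otimes da_j$.
As an $F$-vector space, $V_\lambda$ is presented by the generators $v(a)$ and finitely many \emph{defining identities}: additivity in each variable, the Leibniz rule in each variable, and the symmetry imposed by $e_\lambda$.
Each has the form
\begin{equation}
\label{identity}
\sum_i\mu_i(b)\,v(f_i(b))=0\quad\text{for all }b,
\end{equation}
where the $\mu_i$ and $f_i$ are polynomial maps over $\Q$.

\begin{definition}
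The \emph{tensor cover} $J_\lambda$ consists of the field $F$, with constants for $\Qb$, and a sort $J=F^j\times F$.
The structure on $J$ is the projection to $F^j$, the action of $F$ by translation on the last co-ordinate, and for each defining identity~(\ref{identity}) the function that takes $b$ and points $(f_i(b),r_i)$ to $\sum_i\mu_i(b)r_i$.
The \emph{zero section} $F^j\times\{0\}$ is not part of the structure.
\end{definition}

The automorphisms of $J_\lambda$ over $F$ are the maps $(a,r)\mapsto(a,r+g(v(a)))$ with $g\in\Hom_F(V_\lambda,F)$.
For $\lambda=(1)$ we get the dual numbers.

\begin{definition}
A cover $T$ is a \emph{tensor tower} if there are covers $T=T_0,\dots,T_r$ on the same sorts, and partitions $\lambda_0,\dots,\lambda_{r-1}$, such that:
\begin{itemize}
\item
for $i<r$, there is a $0$-definable set $J$ in $T_i$ such that the structure induced on $(F,J)$ is $J_{\lambda_i}$, and $T_{i+1}$ is the expansion of $T_i$ by the zero section;
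\item
in $T_r$ every element is in $\dcl(F)$.
\end{itemize}
\end{definition}

We fix some notation for multi-additive maps.
For $t,a\in F^j$ and $\epsilon\in\{0,1\}^j$ write $t+\epsilon a=(t_i+\epsilon_ia_i)_i$, and let $\sum^\pm$ denote summation over $\epsilon$ with the sign $(-1)^{j-|\epsilon|}$.
If $\phi$ is additive in each variable then
\begin{equation}
\label{difference}
\phi(a)=\alt\phi(t+\epsilon a).
\end{equation}
A tuple is \emph{generic} if it is algebraically independent.
If $t$ is generic over $a$ then every $t+\epsilon a$ is generic.

\bigskip
\section{Admissible modules}
\label{section-modules}

\noindent
In this section and the next, $k$ is any algebraically closed field of characteristic zero and $F$ is an algebraically closed extension of infinite transcendence degree.
Let $G=\Aut(F/k)$ and $G_K=\Aut(F/K)$, where $K$ ranges over finitely generated extensions of $k$ in $F$.
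A \emph{module} is an $F$-vector space $V$ with a semilinear action of $G$ such that $V$ is the union of the fixed spaces $V_K:=V^{G_K}$.
It is \emph{admissible} if each $V_K$ is finite-dimensional over $K$.
The automorphisms of $K$ over $k$ act on $V_K$.

By Galois descent, $V$ is spanned by the $V_K$ with $K$ purely transcendental.
We also use the familiar fact that
\begin{equation}
\label{wronski}
\parbox{0.8\textwidth}{for any semilinear group action, fixed vectors that are linearly independent over the fixed field are linearly independent.}
\end{equation}

The Schur functors $S_\lambda\Omega_{F/k}$ are simple modules, the empty partition giving $F$.
Indeed, by Galois descent a nonzero submodule meets $K\otimes_kS_\lambda(k\,dx_1+\dots+k\,dx_n)$ for some $K=k(x_1,\dots,x_n)$.
The intersection is stable under translations of the $x_i$, so it is spanned by constant tensors, and $\GL_n(\Q)$ acts irreducibly on those.
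The same holds for every longer generic tuple, so the submodule is everything.

Let $I$ be the kernel of multiplication $F\otimes_\Q F\to F$, and let $P_m=(F\otimes_\Q F)/I^m$ with $F$ acting on the left factor.

\begin{theorem}
\label{linear}
Every admissible module is a sum of quotients of the modules $P_m^{\otimes j}$.
Each of its simple subquotients is isomorphic to some $S_\lambda\Omega_{F/k}$.
If $k=\Qb$ then finitely generated admissible modules have finite length.
\end{theorem}

We begin with one variable.

\begin{lemma}
\label{shift}
Let $K_0$ be a field containing $\Qb$, and $W$ a finite-dimensional vector space over $K_0(x)$ with a semilinear action of $\PGL_2(\Qb)$, acting on $x$ by fractional linear substitutions.
Then $W$ is spanned by vectors fixed by $\tau:x\mapsto x+1$.
\end{lemma}

\begin{proof}
By a \emph{system} on an open set of $\mathbb P^1_{K_0}$ we mean a choice of $\mathcal O_p$-lattice $\Lambda_p\subset W$ for each closed point $p$, which for almost all $p$ is the lattice spanned by one fixed basis.
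This is the same as a vector bundle with generic fibre $W$.
Two systems differ at only finitely many points.
So they coincide if both are invariant under a transformation with no finite orbits on that open set.

The group $\Gamma\cong\mathbb Z^2$ of translations generated by $1$ and $\sqrt2$ acts freely on the closed points of $\mathbb A^1$.
Take any system on $\mathbb A^1$.
For each generator $\gamma$ we have $\gamma\Lambda_p=\Lambda_{\gamma p}$ with finitely many exceptions $p$.
Suppose the orbit $\Gamma p$ contains exceptions, and enclose them in a large box in $\mathbb Z^2$.
The complement of a box in the square grid is connected, so $\gamma^{-1}\Lambda_{\gamma p}$ is the same lattice for all $\gamma$ outside the box.
Transport that lattice to the points inside the box.
Doing this on finitely many orbits gives a $\Gamma$-invariant system $\Lambda$ on $\mathbb A^1$.

By uniqueness, $\Lambda$ is invariant under every translation.
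Its image under a dilation is then translation-invariant too, so by uniqueness again $\Lambda$ is invariant under the stabiliser $B$ of $\infty$.
Moving $\Lambda$ by the group, we get for each $q\in\mathbb P^1(\Qb)$ a system on $\mathbb P^1\setminus\{q\}$ invariant under the stabiliser of $q$.
Any two of these agree where both are defined, since both are invariant under a conjugate of $x\mapsto2x$ fixing the two missing points.
They glue to an equivariant vector bundle $\mathcal W$ on $\mathbb P^1$.

For large $m$, the finite-dimensional $K_0$-space $Y=H^0(\mathcal W(m\cdot\infty))$ spans $W$, and it is stable under $B$.
As $\tau$ is conjugate in $B$ to all its positive powers, it acts on $Y$ as $\exp\nu$ with $\nu$ nilpotent.
The vectors $\exp(-x\nu)y=\sum_i(-x)^i\nu^i(y)/i!$, for $y\in Y$, are fixed by $\tau$ and span $W$.
\end{proof}

\begin{lemma}
\label{multiadditive}
An admissible module $V$ is spanned by the values of $G$-equivariant maps $\phi:F^j\to V$, $j\geq0$, that are additive in each variable.
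\end{lemma}

\begin{proof}
Let $x_1,x_2,\dots$ be generic over $k$, let $K_n=k(x_1,\dots,x_n)$, and let $W_n\subseteq V_{K_n}$ be the $k$-space fixed by the shifts $x_i\mapsto x_i+1$.
Applying Lemma~\ref{shift} to one variable after another gives $V_{K_n}=K_n\otimes_kW_n$.
By~(\ref{wronski}), a finite index subgroup of the group of shifts has no further fixed vectors.
So $\GL_n(\Q)$, acting on $\Q x_1+\dots+\Q x_n$, preserves $W_n$.
Also $W_n\subseteq W_{n+1}$.

We claim that $W_n$ is a polynomial representation of $\GL_n$.
Every finite-dimensional representation of $\SL_n(\Q)$ in characteristic zero is algebraic~\cite{steinberg}.
An element $g\in\GL_n(\Q)$ acts on $W_n\subseteq W_{n+1}$ as $\operatorname{diag}(g,\det g^{-1})\in\SL_{n+1}(\Q)$ does, so $W_n$ is an algebraic representation of $\GL_n$.
Let $u\in W_n$ have weight $(m_1,\dots,m_n)$.
In $W_{n+1}$ it has weight $(m_1,\dots,m_n,0)$ and is fixed by $x_{n+1}\mapsto x_{n+1}+x_i$.
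So it is a highest weight vector for the corresponding $\mathfrak{sl}_2$, and $m_i\geq0$.
This proves the claim.

For $n\geq j$, a polynomial representation of $\GL_n$ of degree $j$ is generated by its vectors of weight $(1^j,0^{n-j})$, and each such vector is the image of $x_1\otimes\dots\otimes x_j$ under an equivariant map from $(k^n)^{\otimes j}$.
So $V$ is spanned by the $G$-conjugates of vectors $u\in W_n$ of such weights, with $n>j$.
Regarding $u$ as an element of $W_{2n}$, we see that it is unchanged when $x_{j+1},\dots,x_n$ are exchanged with new variables.
Any two generic $(n-j)$-tuples over $K_j$ are both independent from a third, so $u$ is fixed by $G_{K_j}$.
Hence there is an equivariant map $\phi$ on generic $j$-tuples with $\phi(x_1,\dots,x_j)=u$.
The description of $u$ as the image of a tensor also shows that
$$\phi(x_1+x_{j+1},x_2,\dots,x_j)=\phi(x_1,x_2,\dots,x_j)+\phi(x_{j+1},x_2,\dots,x_j),$$
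and similarly in the other variables.

Extend $\phi$ to $F^j$ by~(\ref{difference}), taking $t$ generic over $k(a)$.
To see that this is independent of $t$, pass through a third generic tuple and change one co-ordinate at a time, from $t_i$ to $t_i+s$ with $s$ generic over $k(a,t)$.
This adds to each term a value $\phi(\dots,s,\dots)$ that does not depend on $\epsilon_i$, and these cancel in pairs.
Additivity in the $i$th variable follows by telescoping, using $t_i$ for $a_i$ and $t_i+a_i$ for $a_i'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
Let $\phi$ be as in Lemma~\ref{multiadditive}, with $j\geq1$.
Take $x,x_2,\dots,x_j$ generic over $k$, and set $K_0=k(x_2,\dots,x_j)$ and $K=K_0(x)$.
Define $\psi:F\otimes_\Q F\to V$ by $\psi(b\otimes a)=b\,\phi(a,x_2,\dots,x_j)$, and write $\delta a=1\otimes a-a\otimes1$.

Consider the vectors $\omega_m=\psi\big((\delta x)^m\big)\in V_K$.
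They are fixed by $x\mapsto x+1$, since $\delta(x+1)=\delta x$.
So by~(\ref{wronski}) they span a finite-dimensional space over $K_0$.
But $x\mapsto2x$ is $K_0$-linear and multiplies $\omega_m$ by $2^m$.
Hence $\omega_m=0$ for all $m$ beyond some $m_0$.

For $a\in F$ and $t$ generic over $K_0(a)$ we get $\psi\big((\delta t+r\,\delta a)^m\big)=0$ for all $r\in\Q$, and so $\psi\big((\delta a)^m\big)=0$.
Polarising, $\psi(\delta a_1\cdots\delta a_m)=0$ for all $m\geq m_0$ and all $a_i$.
These products span $I^{m_0}$ over $F\otimes1$, so $\psi$ kills $I^{m_0}$.
By additivity the same is true with arbitrary elements in place of $x_2,\dots,x_j$, and the same argument applies to each variable.
So $\phi$ induces a morphism $P_m^{\otimes j}\to V$ for some $m$.
This proves the first assertion.

The module $P_m$ has a finite filtration by quotients of tensor powers of $\Omega_{F/\Q}$, which is an extension of $\Omega_{F/k}$ by a direct sum of copies of $F$.
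So $P_m^{\otimes j}$ has a finite filtration whose factors are direct sums of modules $S_\lambda\Omega_{F/k}$.
When $k=\Qb$ these sums are finite.
The other two assertions follow.
\end{proof}

\bigskip
\section{Extensions}
\label{section-ext}

\noindent
The modules form a Grothendieck abelian category, and $\Ext$ is computed there.

\begin{theorem}
\label{vanishing}
For every module $W$ and every $i\geq0$, $\Ext^i(\Omega_{F/\Q}\otimes_FW,F)=0$.
\end{theorem}

Let $F_K$ be the module with basis $G/G_K$, the set of embeddings of $K$ into $F$ over $k$.
A \emph{free} module is a direct sum of such modules.
Every module is a quotient of a free one, and $\Hom(F_K,F)=K$.

\begin{lemma}
\label{acyclic}
If $W$ is free then $\Ext^i(W,F)=0$ for $i>0$.
\end{lemma}

\begin{proof}
We use induction on $i$.
A class in $\Ext^i(F_K,F)$ is killed by some epimorphism onto $F_K$, and hence by $F_{K'}\to F_K$ for some $K'\supseteq K$.
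The fibred powers of $G/G_{K'}\to G/G_K$ give a free resolution of $F_K$.
By the inductive hypothesis, the class comes from the $i$th cohomology of the complex obtained by applying $\Hom(-,F)$ to this resolution.
That complex consists of the $G_K$-equivariant $F$-valued functions $f(y_0,\dots,y_n)$ of $K$-embeddings $y_l:K'\to F$.
We contract it by averaging over $y_0$.

Fix a transcendence basis $t$ of $K'$ over $K$.
Given $y_1,\dots,y_n$, let $K_1$ be generated over $K$ by their images, and choose $s$ generic over $K_1$.
The average of $f(y_0,y_1,\dots,y_n)$ over the finitely many $y_0$ with $y_0(t)=s$ lies in $K_1(s)$.
Let $hf(y_1,\dots,y_n)\in K_1$ be the constant term of its iterated Laurent expansion at $s=0$.
This does not depend on $s$, and is unaffected by enlarging $K_1$.
So $h$ is a contracting homotopy in positive degrees.
\end{proof}

\begin{lemma}
\label{rational}
Let $C^n$ consist of the elements of $K(a_0,\dots,a_n)$ that are invariant under simultaneous translation of the variables, with the simplicial coboundary $\partial$.
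Then $H^n(C)=0$ for $n\geq2$.
\end{lemma}

\begin{proof}
Let $\widetilde C^n$ consist of the elements of $K(a_0,\dots,a_n)[z]$ invariant under simultaneous translation of all the variables, including $z$.
Differentiation in $z$ gives an exact sequence of complexes $0\to C\to\widetilde C\to\widetilde C\to0$.
So it is enough to show that $H^n(\widetilde C)=0$ for $n\geq1$.
For $f\in\widetilde C^n$, take the polynomial part of $f(t,a_0,\dots,a_{n-1};z)$ as a rational function of $t$, and then put $t=z$.
Taking polynomial parts commutes with translation and with extension of the coefficient field.
So the result is an element $hf\in\widetilde C^{n-1}$, and $h\partial f+\partial hf=f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
Consider the $(n+1)$-tuples from $F$ whose differences $a_l-a_0$ are generic over $K$.
Their $\Q$-spans form a complex, which is a free resolution of $\Q$ over the group ring of $(F,+)$, since any cycle can be coned off from a generic point.
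Its quotient by translations therefore has homology $H_n(F,\Q)=\bigwedge^n_\Q F$.
Inducing from $G_K$ to $G$, we get a complex $D$ of free modules with
$$H_n(D)=F_K\otimes_\Q\textstyle\bigwedge^n_\Q F\qquad\text{and}\qquad\Hom(D,F)=C.$$
By Lemma~\ref{acyclic} there is a spectral sequence $\Ext^p(H_q(D),F)\Rightarrow H^{p+q}(C)$.
Doubling on $(F,+)$ acts on it, and multiplies the $q$th row by $2^q$, so it degenerates.
The row $q=1$ and Lemma~\ref{rational} give $\Ext^p(F_K\otimes_\Q F,F)=0$ for $p\geq1$.

Now $F_K\otimes_\Q F=F_K\oplus(F_K\otimes_FI)$.
A morphism $F_K\otimes_\Q F\to F$ is the same as an additive $G_K$-equivariant map $F\to F$.
Such a map is given generically by an additive rational function, so it is multiplication by an element of $K$, and the morphism kills $F_K\otimes_FI$.
Thus $\Ext^p(W\otimes_FI,F)=0$ for all $p\geq0$ when $W$ is free.
By dimension shifting this holds for every $W$.

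The normalised Hochschild complex of $F$ over $\Q$ has the module $I^{\otimes n}$ in degree $n$.
By the Hochschild--Kostant--Rosenberg theorem~\cite[\S3.2]{loday}, the natural map from it to the complex $(\Omega^n_{F/\Q})_n$ with zero differential is a quasi-isomorphism.
Discard the direct summand $F$ in degree zero and tensor with $W$.
Every term of the resulting complex has vanishing $\Ext^*(-,F)$.
Hence so does every $\Omega^n_{F/\Q}\otimes_FW$ with $n\geq1$.
\end{proof}

\bigskip
\section{Liaison groups}
\label{section-liaison}

\noindent
From now on $k=\Qb$.
In this section and the next, up to Theorem~\ref{main}, $T$ is a cover of finite type in which $\dcl(\emptyset)$ is a model, and $\U$ is its countable saturated model.
Let $E=\Aut(\U)$ and $H=\Aut(\U/F)$, so that $E/H=G$.
Fix a $0$-definable map $S\to A\subseteq F^n$ with internal fibres.
For a finite tuple $a$ from $A$, let $S_a$ be the union of the corresponding fibres and $N_a=\Aut(S_a/F)$.

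The letter $L$ denotes an algebraically closed subfield of finite transcendence degree.
Let $S_L$ be the union of the fibres over $A(L)$, let $H(L)\leq H$ be its pointwise stabiliser, and set $N_L=H/H(L)$.
A model containing $a$ contains parameters witnessing the internality of $S_a$.
In particular $H(k)=H$.

\begin{lemma}
\label{algebraic}
For each $L$ there is a finite tuple $a$ from $A(L)$ with $N_L=N_a$.
\end{lemma}

\begin{proof}
Take a model with field $L$, generated over $L$ by a finite tuple $c$.
Then $S_L\subseteq\dcl(F,c)$.
By $\omega$-stability, $\tp(c/F\cup S_L)$ is definable over a finite subset $B$ of $F\cup S_L$.
Suppose $h\in H$ fixes $B$, so that it preserves this type.
If $s=f(c,e)\in S_L$, with $f$ a $0$-definable function and $e$ from $F$, then also $hs=f(c,e)$.
So $h\in H(L)$.
Let $a$ list the points of $A$ below $B\cap S_L$.
\end{proof}

Although the fibres are not independent, those over independent fields are.

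\begin{lemma}
\label{independence}
If $L_1$ and $L_2$ contain $L_0$ and are algebraically independent over it, then $H(L_0)=H(L_2)H(L_1)$.
\end{lemma}

\begin{proof}
Choose $a_i$ for $L_i$ by Lemma~\ref{algebraic}, and a tuple $x_0$ from $S_{a_1}$ with trivial stabiliser in $N_{a_1}$.
Let $Y$ be the set of pairs $(x,hx)$, where $h\in H(L_0)$ and $x$ is a tuple from $S_{a_1}$ of the same length as $x_0$.
It is definable by Fact~\ref{galois}(ii), and is invariant over $a_0a_1$, so it is $L_1$-definable.

Given a formula $\varphi$, consider the tuples $b$ from $A$, of the same length as $a_2$, such that $\varphi(x,y,z)\leftrightarrow\varphi(x',y,z)$ for all $(x,x')\in Y$, all $y$ from $S_b$ and all $z$ from $F$.
They form a constructible set over $L_1$ that contains every such tuple from $A(L_0)$.
As $\tp(a_2/L_1)$ is finitely satisfiable in $L_0$, this set contains $a_2$.
So for $h\in H(L_0)$ the tuples $x_0$ and $hx_0$ have the same type over $F\cup S_{a_2}$.
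Thus $hx_0=h'x_0$ for some $h'\in H(L_2)$, and $h'^{-1}h\in H(L_1)$.
\end{proof}

\begin{proposition}
\label{unipotent}
Each $N_L$ is connected and unipotent.
\end{proposition}

\begin{proof}
We prove this for $Q=H(L_0)/H(L)$, whenever $L_0\subseteq L$.
Let $x$ be a transcendence basis of $L$ over $L_0$, and $y$ an independent copy of it.
Let $L'$ and $L_i$ be the algebraic closures of $L_0(x,y)$ and $L_0(x+iy)$, for $i\in\mathbb N$.
The $L_i$ are conjugate to $L$ and pairwise independent over $L_0$.
Any two pairs of them are conjugate by an automorphism that fixes $L_0$ and preserves $L'$.
Write $Q'$ and $Q_i$ for the corresponding algebraic groups.
By Lemma~\ref{independence}, the map $Q'\to Q_i\times Q_j$ is surjective for $i\neq j$.

If $Q$ had a nontrivial finite quotient then so would each $Q_i$, and $Q'$ would have infinitely many distinct definable subgroups of finite index.
So $Q$ is connected, and this holds for all pairs $L_0\subseteq L$.
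A connected algebraic group has only finitely many normal algebraic subgroups with simple adjoint quotient, so the same argument shows that $Q$ is solvable.

Let $B'$ and $B_i$ be the quotients of $Q'$ and $Q_i$ by their unipotent radicals.
These are semiabelian varieties.
The kernel $H(L_i)/H(L')$ of $Q'\to Q_i$ is connected, and hence so is the kernel $Z_i$ of $B'\to B_i$.
For each $m$ the $m$-torsion subgroup $B'[m]$ is finite, so $Z_i[m]=Z_j[m]$ for some $i\neq j$.
By conjugacy of pairs, $Z_0[m]=Z_1[m]$ for all $m$.
Torsion is dense in a semiabelian variety, so $Z_0=Z_1$.
But $Z_0+Z_1=B'$, because $B'\to B_0\times B_1$ is surjective.
Hence $B_0$ is trivial.
\end{proof}

By a \emph{character} we mean a homomorphism $\chi:H\to(F,+)$ that is induced by a definable homomorphism on some $N_L$.
The characters form an $F$-vector space $X$, on which $E$ acts by $(e\chi)(h)=e\big(\chi(e^{-1}he)\big)$.
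Here $H$ acts trivially.
By Fact~\ref{galois}(i), the stabiliser in $E$ of a finite tuple maps onto a group containing some $G_K$.
So $X$ is a module in the sense of Section~\ref{section-modules}.

\begin{lemma}
\label{characters}
The module $X$ is admissible and has no nonzero $G$-fixed vectors.
For every submodule $V$, the evaluation map $H\to\Hom_F(V,F)$ is surjective.
\end{lemma}

\begin{proof}
Suppose $\chi$ is fixed by $G_K$, and let $L_0$ be the algebraic closure of $K$.
Then $\chi$ kills $H(L_1)$ for some $L_1\supseteq L_0$.
It also kills $H(L_2)$ for a conjugate $L_2$ that is independent from $L_1$ over $L_0$.
By Lemma~\ref{independence} it is a character of the algebraic group $N_{L_0}$.
So $X_K$ is finite-dimensional by~(\ref{wronski}), and $X_k=0$.

Write $F$ as the union of a chain $L_1\subseteq L_2\subseteq\cdots$, and let $V(L_m)$ consist of the elements of $V$ that factor through $N_{L_m}$.
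The image of $N_{L_m}$ in the dual of $V(L_m)$ is a subspace with zero annihilator, so it is everything.
Given $g\in\Hom_F(V,F)$, the elements of $N_{L_m}$ inducing $g$ on $V(L_m)$ thus form a coset of an algebraic subgroup.
These cosets form an inverse system, whose images stabilise at each level by the descending chain condition.
So there is a compatible sequence.
It gives a permutation of $S$ that is elementary over $F$, and this extends to an element of $H$.
\end{proof}

\bigskip
\section{The classification}
\label{section-classification}

\noindent
Let $V$ be a simple submodule of $X$.
By Theorem~\ref{linear} and Lemma~\ref{characters} we may identify it with $V_\lambda$, for a partition $\lambda$ of some $j\geq1$.
We will find a copy of $J_\lambda$ in $\U$, first as a set with an action of $E$ and then as a definable set.

\begin{lemma}
\label{torsors}
There is an exact sequence $0\to F\to\widetilde V\to V\to0$ of vector spaces with semilinear $E$-actions, such that each vector of $\widetilde V$ is fixed by the stabiliser of a finite tuple from $\U$, and $hu=u+\chi(h)$ whenever $h\in H$ and $u\in\widetilde V$ lies above $\chi$.
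\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of triples $(x,\chi,c)$, where $x$ and $c$ are finite tuples from $S$ and $F$ and $\chi\in V$, such that $\chi$ vanishes on the stabiliser of $x$ in $H$, and $G_{k(c)}$ fixes both $\chi$ and the $H$-orbit of $x$.
Every $\chi\in V$ occurs.
The stabiliser in $G$ of the $H$-orbit of such a triple is exactly $G_{k(c)}$.
So the module $\Phi$ with basis $\Sigma/H$ is free, and it maps onto $V$, with kernel $R$ say.

Let $\widetilde\Phi$ be the vector space generated by a symbol $\mathbf 1$ and the elements of $\Sigma$, subject to
$$(hx,\chi,c)=(x,\chi,c)+\chi(h)\mathbf 1\qquad(h\in H).$$
Since $\chi$ vanishes on the stabiliser of $x$, this is an extension of $\Phi$ by $F\mathbf 1$.
The group $E$ acts semilinearly on it, and $h\in H$ adds $\chi(h)\mathbf 1$ to any vector lying above $\chi\in V$.
In particular $H$ acts trivially on the preimage $\widetilde R$ of $R$, which is therefore an extension of $R$ by $F$ in the category of modules.

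In the exact sequence $\Ext^1(\Phi,F)\to\Ext^1(R,F)\to\Ext^2(V,F)$ the first term vanishes by Lemma~\ref{acyclic}.
The last vanishes by Theorem~\ref{vanishing}, because $V$ is a summand of $\Omega_{F/\Q}^{\otimes j}$.
(This is where we need $k=\Qb$.)
So $F\mathbf 1$ has an invariant complement $R'$ in $\widetilde R$, and we set $\widetilde V=\widetilde\Phi/R'$.
\end{proof}

Let $J$ be the set of pairs $(a,u)$ with $a\in F^j$ and $u\in\widetilde V$ lying above $v(a)$.
For each defining identity~(\ref{identity}) we have an $F$-valued function $\sum_i\mu_i(b)u_i$ of the points $(f_i(b),u_i)$.
Choosing an $F$-linear section of $\widetilde V\to V$ identifies $(F,J)$, with these functions, with $J_\lambda$.
The group $E$ acts on it by automorphisms.

\begin{lemma}
\label{definable}
The set $J$ can be identified, $E$-equivariantly, with a $0$-definable set in $\U^{\operatorname{eq}}$, in such a way that the structure induced on $(F,J)$ is $J_\lambda$.
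\end{lemma}

\begin{proof}
We use two principles: an $E$-equivariant function on the realisations of a complete type is definable, and a function with type-definable graph is definable on its domain.

Take a point of $J$ above a generic tuple, and a finite tuple of type $p$ whose stabiliser fixes it.
This gives an equivariant map $y\mapsto(a(y),u(y))$ from the realisations of $p$ to $J$.
If $a(y)=a(y')$ then $u(y)-u(y')\in F$.
This difference is definable on each of the finitely many types of pairs that are independent over $a(y)$.
It is then definable on all pairs, since it equals $\big(u(y)-u(y'')\big)-\big(u(y')-u(y'')\big)$ for any $y''$ above $a(y)$ that is independent from $yy'$ over $a(y)$.

Consider a family of true relations $\sum_i\mu_i(b)v(a_i(b))=0$, where $b$ ranges over a type-definable set, the $\mu_i$ and $a_i$ are definable, and every $a_i(b)$ is generic.
Call it \emph{good} if $\sum_i\mu_i(b)u(y_i)\in F$ is a definable function of $b$ and of realisations $y_i$ of $p$ with $a(y_i)=a_i(b)$.
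If $b$ ranges over a complete type then the family is good: the function is definable on one complete type of $(b,(y_i)_i)$, and the previous paragraph lets us change the $y_i$.
Goodness is preserved by substitution of parameters and by linear combinations with definable coefficients.
It is also preserved by cancelling equal terms and by discarding parameters that no longer occur, since a projection of a type-definable graph is type-definable.

For $a\in F^j$ and $t$ generic over $a$, we have $v(a)=\sum^\pm v(t+\epsilon a)$.
So the type-definable set of tuples $(a,t,(y_\epsilon)_\epsilon,r)$, with $t$ generic over $a$, $a(y_\epsilon)=t+\epsilon a$ and $r\in F$, maps onto $J$ by
$$(a,t,(y_\epsilon)_\epsilon,r)\mapsto\Big(a,\ r+\alt u(y_\epsilon)\Big).$$
The last paragraph of the proof of Lemma~\ref{multiadditive} derives the relation $\sum^\pm v(t+\epsilon a)=\sum^\pm v(t'+\epsilon a)$, uniformly in $(a,t,t')$, from generic instances of additivity.
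So this relation is good.
Hence the difference of two points of $J$ over the same $a$ is a definable function of their representatives.
It follows that $J$ is a type-definable set of imaginaries, with definable projection and translations.
As it maps onto $F^j$ and each fibre is a single orbit of $F$, it is definable by compactness.

The functions attached to the additivity identities are definable, by the telescoping in that same paragraph.
Now let $\rho(b)$ be the formal sum on the left of one of the other identities~(\ref{identity}).
Modulo additivity relations, $\rho(b)$ is additive in each co-ordinate of $b$.
So $\rho(b)-\sum^\pm\rho(t+\epsilon b)$ is a fixed linear combination of instances of additivity, with coefficients polynomial in $b$ and $t$.
For $t$ generic over $b$, each $\rho(t+\epsilon b)$ is a generic instance of the identity, on which the attached function is definable.
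Hence it is definable for all $b$.

The induced structure on $(F,J)$ is thus an expansion of $J_\lambda$.
By Lemmas~\ref{characters} and~\ref{torsors}, $E$ maps onto $\Aut(J_\lambda)=\Hom_F(V,F)\rtimes G$.
So tuples with the same type in $J_\lambda$ have the same type in $\U$, and by compactness the two structures have the same $0$-definable sets.
\end{proof}

\begin{lemma}
\label{expand}
Let $\U^+$ be the expansion of $\U$ by the zero section of $J$.
Its theory $T^+$ is a cover of finite type in which $\dcl(\emptyset)$ is a model, $\U^+$ is saturated, and $\Aut(\U^+/F)$ is the kernel of $H\to\Hom_F(V,F)$.
\end{lemma}

\begin{proof}
In a sufficiently saturated model of $T^+$, any automorphism of the field over $k$ extends co-ordinatewise to $J=F^j\times F$.
The extension preserves the zero section.
It is elementary for $T$ by Lemma~\ref{definable}, so it extends to the whole model, as $T$ is stable.
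Thus every automorphism of the field over $k$ lifts, and so $F$ is stably embedded with no new structure~\cite[Appendix]{ch}.
So $T^+$ is a cover.
It inherits analysability and finite type from $T$.
By Fact~\ref{ladder}, $\U^+$ is saturated and the prime model of $T^+$ is an expansion of that of $T$.
Finally, $h\in H$ preserves the zero section if and only if it acts trivially on $J$.
\end{proof}

\begin{theorem}
\label{main}
Let $T$ be an uncountably categorical cover of $\ACF$ in which $\dcl(\emptyset)$ is a model.
Then $T$ is of finite type if and only if it is a tensor tower.
\end{theorem}

\begin{proof}
Suppose $T$ is of finite type.
Let $S\to A$ be the first step of an analysis for which $S\not\subseteq\dcl(F)$.
By elimination of imaginaries in $\ACF$ we may take $A\subseteq F^n$.
It suffices to show that finitely many applications of Lemma~\ref{expand} bring $S$ into $\dcl(F)$, for we can then go on to the next step of the analysis.

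Let $L$ have transcendence degree $n$.
Every point $a\in A$ has a conjugate in $A(L)$.
So by Proposition~\ref{unipotent} the groups $N_a$, for single points $a$, are connected and unipotent of bounded dimension.
We use induction on the largest of these dimensions.
If it is zero then $H$ fixes $S$, and $S\subseteq\dcl(F)$.

Otherwise, let $Y\subseteq X$ be spanned by the characters of these groups $N_a$.
As a module, $Y$ is generated by finitely many characters of $N_L$.
So by Theorem~\ref{linear} it has a composition series $0=Y_0\subset\dots\subset Y_s=Y$.
Apply Lemmas~\ref{torsors}--\ref{expand} to $V=Y_1$.
Since $H\to\Hom_F(Y,F)$ is surjective, restriction embeds $Y/Y_1$ in the module of characters of $\Aut(\U^+/F)$.
We can therefore apply the lemmas in $T^+$ to $Y_2/Y_1$, and so on.
After $s$ steps, the automorphisms over $F$ are killed by every character of every $N_a$.
So they act on each fibre through the commutator subgroup of $N_a$, and the largest dimension has dropped.

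Conversely, suppose $T=T_0,\dots,T_r$ is a tensor tower, and let $M\models T$ have field $L$ of finite transcendence degree.
There is a model of $T_r$ with field $L$, so by Fact~\ref{ladder} we can expand $M$ to one.
An automorphism of $J_\lambda(M)$ over $L$ is given by a map $L^j\to L$ that is a derivation in each variable.
It is thus determined by its effect on finitely many points.
Let $c$ consist of representatives of such points for all $r$ tensor covers in the tower.
An automorphism of the $T$-structure $M$ over $Lc$ is trivial on the first tensor cover, so it preserves the $T_1$-structure.
It is then trivial on the second, and so on.
So it preserves the $T_r$-structure, and is the identity.
As $M$ is countable and atomic over $Lc$, it follows that $M\subseteq\dcl(L,c)$.
\end{proof}

\begin{corollary}
\label{finiteness}
Let $T$ be a cover of finite type, with its prime model named.
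\begin{itemize}
\item[(a)]
The sorts of $T$ can be identified with constructible sets, by the identity on $F$, so that every $0$-definable set is constructible over $\Qb$.
In particular $T$ is interpretable in $\ACF$ with algebraic parameters.
\item[(b)]
The group $\Aut(\U/F)$ has a finite subnormal series whose factors are of the form $\Hom_F(V_\lambda,F)$.
\item[(c)]
The language of $T$ is finitely generated over that of $F$ with constants for $\Qb$.
Up to interdefinability there are only countably many such $T$.
\end{itemize}
\end{corollary}

\begin{proof}
Part~(a) holds because $T$ is a reduct of $T_r$, and~(b) follows from Lemmas~\ref{characters} and~\ref{expand}.

For~(c) we go down the tower.
The language of $T_r$ is generated by one bijection for each sort.
Suppose that of $T_{i+1}$ is finitely generated.
Choose finitely many $T_i$-formulas that define $J$ with its structure as $J_{\lambda_i}$, and that together with the zero section generate $T_{i+1}$.
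Let $\sigma$ preserve these formulas and the field with its constants.
On $(F,J)$ it agrees with some $T_i$-automorphism $e$.
Then $e^{-1}\sigma$ also preserves the zero section, so it is a $T_{i+1}$-automorphism.
Hence $\sigma$ is a $T_i$-automorphism, and Fact~\ref{galois}(iii) applies.
Together with~(a), this shows that $T$ is specified by finitely many constructible sets over $\Qb$.
\end{proof}

Recall that the \emph{canonical base property} asks that the type of the canonical base of a stationary type, over a realisation of that type, be almost internal to the non-locally-modular minimal types.
It holds for internal covers, is unaffected by naming parameters, and fails for the dual numbers; see~\cite{hpp,pp}.

\begin{corollary}
\label{cbp}
A cover of finite type is either internal, or else has a definable set on which, after naming parameters, the induced structure is that of the dual numbers $J_{(1)}$ with a finite-dimensional submodel named.
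So it has the canonical base property if and only if it is internal.
\end{corollary}

\begin{proof}
If the tower has length zero the cover is internal.
Otherwise it contains some $J_\lambda$ with its induced structure.
Take $a_2,\dots,a_j$ generic, and name a submodel of $J_\lambda$ whose field $L$ is the algebraic closure of $\Q(a_2,\dots,a_j)$.
The automorphisms over $F$ are now the functionals on $V_\lambda/V'$, where $V'$ is spanned by $v(L^j)$.
The fibres over the points $(x,a_2,\dots,a_j)$, for $x\in F$, carry the structure of $J_{(1)}$.

The derivation $x\mapsto v(x,a_2,\dots,a_j)$ induces a map $\Omega_{F/L}\to V_\lambda/V'$.
For $x\notin L$, the vector $v(x,a_2,\dots,a_j)$ is a nonzero combination of tensors in which $dx$ occurs once, so it is not in $V'$.
As $\Omega_{F/L}$ is a simple module for $\Aut(F/L)$, the map is injective.
So every derivation of $F$ over $L$ acts on this copy of $J_{(1)}$, and Fact~\ref{galois}(iii) shows that it has no further structure.
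\end{proof}

The finite rank part of $\operatorname{DCF}_0$ has the canonical base property~\cite{pz}.
So an analysable cover of the constants arising there is either internal or not of finite type.
This applies, for instance, to the group defined by $\delta(\delta x/x)=0$ that is discussed in~\cite{hm}.

Some finiteness hypothesis is needed in Corollary~\ref{finiteness}.
Part~(a) fails for the finite covers of~\cite{hz}, and the following shows that~(c) fails too.

\begin{example}
Let $S=F\times F\to F$, with $F$ acting on the fibres by translation.
Given a set $Z$ of primes, add the functions $(a,r)\mapsto(pa,r)$ for $p\in Z$.
The automorphisms over $F$ are given by the functions $F\to F$ that are invariant under multiplication of the argument by each $p\in Z$.
So we get continuum many analysable covers, and the language is not finitely generated when $Z$ is infinite.
\end{example}

We leave two questions open.
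The first is whether, when finite-dimensional models are only assumed to be algebraic over finite sets, the theory is a finite cover of one of finite type.
The second concerns positive characteristic.
A perfect field has no nonzero derivations, and we expect every cover of finite type to be internal there.

\bigskip

\end{document}
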